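\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cS}{\mathcal S}
\newcommand{\tO}{\tilde O}
\newcommand{\eps}{\varepsilon}

\title[Expansion along stratified singularities]
{Expansion of K\"ahler-Einstein metrics along stratified conical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a non-collapsed limit of polarized K\"ahler-Einstein manifolds, whose singularities are isomorphic to their tangent cones, has a joint asymptotic expansion along strata of any dimension and depth. This applies at every point of a smoothable projective symplectic variety.
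\end{abstract}

\maketitle

\section{Introduction}

Let $(Z,\omega)$ be a pointed Gromov-Hausdorff limit of complete polarized K\"ahler-Einstein manifolds of complex dimension $n$, with Einstein constants in $[-1,1]$ and with a positive lower bound for the volume of the unit balls at the base points. We call $Z$ a \emph{limit space}. By Donaldson and Sun \cite{DS1,DS2}, $Z$ is a normal variety and has a unique tangent cone $Z_p$ at each point $p$. This is an affine variety with a Ricci-flat cone metric $\ddb R^2$. Lengths are normalized so that $R$ is the distance to the vertex $o$, and we write $B_s=\{R<s\}$. The point $p$ is called \emph{conical} if the germs $(Z,p)$ and $(Z_p,o)$ are biholomorphic.

Singular K\"ahler-Einstein metrics were constructed in great generality in \cite{EGZ}, and it is a basic problem to describe them near the singular set. Hein and Sun \cite{HS} proved that at a class of isolated conical points the metric converges to the cone metric at a polynomial rate. Benabida \cite{Ben} improved this to a complete expansion. When the singularities are not isolated, the link of the cone is itself singular, and one expects a tower of cone bundles, that is, an iterated edge metric. A notion of stratified K\"ahler metric of this kind was proposed by de Borbon and Spotti \cite{dBS}, who remarked that an existence theory seemed out of reach. The closest result is due to Chiu and Sz\'ekelyhidi \cite[Theorem 1.1]{CS}. At any conical point $p$ they found a biholomorphism of germs $\Phi:(Z_p,o)\to(Z,p)$ and $K,\alpha>0$ such that, for all small $s$,
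\begin{equation}\label{eqn:chart}
\Phi^*\omega=\ddb(R^2+u_s)\quad\text{on } B_s^{\reg},\qquad |u_s|\le Ks^{2+\alpha}.
\end{equation}
We call such a map a \emph{chart} at $p$. This estimate concerns potentials, and it is used in \cite{CS} to control the metric away from the singular set.

In this paper we describe the metric up to the singular set and to all orders, with no restriction on the dimension or the depth of the strata. Our only assumption is
\begin{enumerate}
\item[(S)] every point of $Z$ in a neighborhood of $p$ is conical.
\end{enumerate}
Some assumption is needed, since even polynomial convergence fails in general \cite{Zh}.

The statement requires polar coordinates adapted to all the strata. Write a tangent cone as $M=\mathbb C^k\times C$ with $k$ maximal, and call $S=\mathbb C^k\times\{o\}$ its \emph{spine}. Translation by $\xi\in\mathbb C^k$, dilation by $t>0$ and the Reeb flow for time $\theta\in\mathbb R$ give automorphisms
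\[
A_{\xi,t,\theta}(y)=\xi+te^{i\theta}y
\]
of $M$. A \emph{flag} at $p$ is a sequence of cones $M_j=\mathbb C^{k_j}\times C_j$ and charts $\Phi_j$, $0\le j\le d$, obtained as follows. First, $M_0=Z_p$ and $\Phi_0$ is a chart at $p$. If $M_{j-1}$ is not flat, we pick a point of its unit ball outside its spine, and let $M_j$ and $\Phi_j$ be the tangent cone and a chart of $M_{j-1}$ at that point. Under (S) these charts exist (Lemma \ref{lem:charts}). Since $k_j>k_{j-1}$, the process ends with $M_d=\mathbb C^n$. The \emph{iterated polar coordinates} of the flag are given by
\[
\pi(\xi,t,\theta)=\Phi_0\circ A_{\xi_0,t_0,\theta_0}\circ\Phi_1\circ\cdots\circ A_{\xi_{d-1},t_{d-1},\theta_{d-1}}\circ\Phi_d(\xi_d).
\]
This is a submersion to $Z^{\reg}$, holomorphic in the $\xi_j$ and $\log t_j+i\theta_j$. For small $c$ it is defined on
\[
\mathcal D_c=\{|\xi_j|<c,\ 0<t_j<c,\ \theta_j\in\mathbb R\}.
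\]

Next we list the exponents. For $M=\mathbb C^k\times C$, let $\Sigma$ be the set of degrees of the nonconstant homogeneous harmonic functions on $C$. Let $\Gamma(M)$ be the smallest set that is closed under addition and contains
\begin{enumerate}[(T1)]
\item $0$, $1$ and all $\sigma\in\Sigma$;
\item $\sigma+\sigma'-2$ for $\sigma,\sigma'\in\Sigma$;
\item $\sigma-2$ for $\sigma\in\Sigma$ with $\sigma\ge2$.
\end{enumerate}
A function on $\mathcal D_c$ is \emph{conormal} if it is bounded together with all its derivatives in $(\xi,\log t,\theta)$. A conormal function $f$ is \emph{polyhomogeneous} if for each $j$ and $q$ there is a nonzero polynomial $P$, with all roots in $\Gamma(M_j)$, such that $t_j^{-q}P(t_j\partial_{t_j})f$ is conormal. This is the usual notion on a manifold with corners \cite{Mel}. Integration in the $t_j$ gives compatible expansions at all the faces $\{t_j=0\}$, and at the corner
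\[
f\sim\sum_{\mu,l} a_{\mu,l}(\xi,\theta)\prod_{j}t_j^{\mu_j}(\log t_j)^{l_j},\qquad \mu_j\in\Gamma(M_j).
\]
The coefficients are smooth, finitely many $l$ occur for each $\mu$, and the expansions can be differentiated.

Our main result is the following.

\begin{thm}\label{thm:main}
Let $p$ be a point of a limit space satisfying (S), and let $\varphi$ be a bounded potential of $\omega$ near $p$. For each flag at $p$ there is $c>0$ such that $\varphi\circ\pi$, and hence $\pi^*\omega=\ddb(\varphi\circ\pi)$, is polyhomogeneous on $\mathcal D_c$. Finitely many of the sets $\pi(\mathcal D_c)$ cover the regular part of a neighborhood of $p$.

Moreover, let $\rho$ be the distance to the singular set of $Z_p$. For each chart $\Phi$ at a singular point $p$ there is $\gamma>0$ such that, near the vertex,
\begin{equation}\label{eqn:leading}
|\nabla^l(\Phi^*\omega-\ddb R^2)|\le K_lR^\gamma\rho^{-l},\qquad l=0,1,2,\dots.
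\end{equation}
\end{thm}

The estimate \eqref{eqn:leading} also applies to the cones $M_j$. It identifies the leading term of the expansion as an iterated cone metric. When $Z_p=\mathbb C^k\times C$ and $C$ has a smooth link $Y$, we have $d=1$ and the theorem reads
\[
\varphi\circ\Phi\sim\sum_{\mu\in\Gamma(Z_p)}\ \sum_{l\le l(\mu)}a_{\mu,l}\,r^\mu(\log r)^l,
\]
where $r$ is the radius on $C$ and the $a_{\mu,l}$ are smooth on $\{|\xi|<c\}\times Y$. We make no claim about convergence.

The proof has three steps. The first is an induction on $n-k$, which turns the decay argument of \cite{CS} into an estimate for the metric. It closes because we compare two arbitrary solutions, and not only a solution with the cone. A parallel induction bounds $\partial\bar\partial v$ by $\Delta v$, with an arbitrarily small loss $\rho^{-\delta}$. This is enough to differentiate the equation along the spine any number of times.

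The second step is an expansion on a slice $\{\xi\}\times C$. Passing from tangential regularity to an expansion is a standard scheme for edge problems, used for cone angles along a smooth divisor by Jeffres, Mazzeo and Rubinstein \cite{JMR}. We use the version of Yin and Zheng \cite{YZ}, in which all tangential derivatives are expanded simultaneously at a fixed $\xi$. We also use their observation that the mixed derivatives enter the equation in pairs. Here the slice is a cone with a singular link.

The estimates in both steps are uniform over all solutions close to the cone. The last step applies them at each level of a flag and obtains the joint expansion by interpolation.

For hyperk\"ahler limits, Namikawa and Odaka \cite{NO} have shown that (S) always holds. So in this case we get a description with no assumption on the singularities. It extends to all dimensions the fact that non-collapsed limits of polarized K3 surfaces are orbifolds.

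\begin{cor}\label{cor:main}
The conclusions of Theorem \ref{thm:main} hold at every point for the singular Ricci-flat metric on a polarized projective variety $X$ in either of the following cases:
\begin{enumerate}
\item $X$ is a symplectic variety with a projective symplectic resolution or a polarized smoothing;
\item $X$ is a Calabi-Yau variety with canonical singularities and a polarized Calabi-Yau smoothing, and each germ of $X$ is isomorphic to the vertex of a Ricci-flat K\"ahler cone.
\end{enumerate}
\end{cor}

The first case includes O'Grady's singular ten-dimensional moduli spaces. The second includes the hypersurface $\{f_1f_2+f_3f_4=0\}\subset\mathbb P^{n+1}$ of degree $n+2$ with general $f_i$, which has nodes along a submanifold of dimension $n-3$.

\section{Preliminaries}

In this section we collect the known results that we use, introduce a class of solutions adapted to rescalings and charts, and write the equation on a slice.

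\subsection{Tangent cones}\label{subsec:cones}

Let $M=\mathbb C^k\times C$ be a tangent cone of a limit space, with $k$ maximal, and let $m=n-k$. Points are written $(\xi,x)$, so that $R^2=|\xi|^2+r(x)^2$. Norms and $\nabla$ refer to $\omega_M=\ddb R^2$, and $\Delta_\omega=\tr_\omega\ddb$. If $m>0$, the distance $\rho$ to the singular set is homogeneous of degree one, is independent of $\xi$, and satisfies $\rho\le r$. If $m=0$, we put $\rho=1$. Differential equations are imposed on the regular part. Harmonic and pluriharmonic functions are understood to be locally bounded on $M$.

\begin{enumerate}[(F1)]
\item $M$ is again a limit space \cite{DS2}. Its tangent cones at points outside $S$ split off $\mathbb C^{k+1}$ \cite{CC,CCT}. The tangent cone of a limit space, as an affine variety with a vertex, depends only on the analytic germ \cite{LWX}.

\item $M$, $C$ and the link $Y$ of $C$ are RCD spaces \cite{Gig,Ket1}, so they are doubling and have a Poincar\'e inequality. The volume of $\{\rho<s\}\cap B_1$ is $O(s^3)$ \cite{CN}. Hence the singular set has zero capacity and $\rho^{-1}\in L^2_{loc}$. It follows that a bounded solution of $\Delta_\omega v=f\in L^p$, $p>n$, with $\omega$ K\"ahler and uniformly equivalent to $\omega_M$, is a weak solution and satisfies the energy and De Giorgi-Nash-Moser estimates. The same is true locally on any limit space.

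Harmonic functions satisfy the interior gradient estimate. The spectrum of $Y$ is discrete, and $\Sigma\subset(1,\infty)$ by the Obata theorem \cite{Ket2}, since $C$ contains no line. Let $\mathcal H_s$ be the finite dimensional span of the homogeneous harmonic functions on $M$ of degree less than $s$. By separation of variables, if $v$ is harmonic on $B_1$ and $|v|\le1$, there is $H\in\mathcal H_s$ with
\begin{equation}\label{eqn:harm}
|H|\le K_s,\qquad |v-H|\le K_sR^s\quad\text{on }B_1.
\end{equation}

\item (\cite[Lemma 3.1]{CS}, extending \cite[Theorem 2.14]{HS}.) The elements of $\mathcal H_2$ are pluriharmonic. A homogeneous harmonic function of degree $2$ is the sum of a pluriharmonic one and of one, $Q$, whose gradient is a real holomorphic vector field commuting with dilations.

\item (\cite{Sav}, in the form of \cite[Lemma 3.3]{CS}.) Let $\omega=\omega_M+\ddb u$ be a K\"ahler metric on $B_1^{\reg}$ with
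\begin{equation}\label{eqn:KE}
\operatorname{Ric}\omega=-\lambda\omega,\qquad \omega^n=e^F\omega_M^n.
\end{equation}
Let $\Omega\subset B_1^{\reg}$ be compact. If $e=\sup|u|+|\lambda|+\sup|F|$ is small, depending on $\Omega$, then $\|u\|_{C^l(\Omega)}\le K_{l,\Omega}\,e$ for all $l$.

\item (\cite[Theorem 2.1]{CS}.) There is $K$ with the following property. For each $\eta>0$ there are $\eps>0$ and a compact $\Omega\subset M^{\reg}$ such that, if $(\omega_M+\ddb u)^n=e^F\omega_M^n$ on $B_2^{\reg}$ and $|u|,|F|<\eps$, then
\[
\sup_{B_1}|u|\le K\Big(\sup_{\Omega\cap B_2}|u|+\sup_{B_2}|F|+\eta\sup_{B_2}|u|\Big).
\]
\end{enumerate}

\subsection{Rescalings and charts}

For metrics on $B_1^{\reg}$, let $d(\omega,\omega')$ be the infimum of $\sup_{B_1}|u|$ over the continuous functions $u$ with $\omega-\omega'=\ddb u$. Let $\cS(\eps)=\cS_M(\eps)$ be the set of K\"ahler metrics on $B_1^{\reg}$ satisfying \eqref{eqn:KE} with
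\[
d(\omega,\omega_M)+|\lambda|+\sup|F|<\eps .
\]
If $\varphi$ is a bounded potential of such a metric, then $h=F-\lambda\varphi$ is pluriharmonic and
\begin{equation}\label{eqn:MA}
(\ddb\varphi)^n=e^{\lambda\varphi+h}\omega_M^n .
\end{equation}
We write $A_{\xi,t}=A_{\xi,t,0}$ and $\omega_{\xi,t}=t^{-2}A_{\xi,t}^*\omega$. For a chart $\Phi$, we put $\Phi^s(y)=\Phi(sy)$.

\begin{lem}\label{lem:charts}
(1) If (S) holds at $p$, then every point of $Z_p$ is conical.

(2) If $\Phi$ is a chart of a limit space $(Z,\omega)$ and $\eps>0$, then $s^{-2}(\Phi^s)^*\omega\in\cS(\eps)$ for all small $s$.

(3) Let $\Phi$ be a chart of $(M,\omega_M)$ at a point of $B_1$ with tangent cone $M'$, and let $\eps'>0$. For each small $s$ there is $\eps>0$ such that $\omega\mapsto s^{-2}(\Phi^s)^*\omega$ maps $\cS_M(\eps)$ to $\cS_{M'}(\eps')$. This map increases $d$ by at most the factor $s^{-2}$.
\end{lem}

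\begin{proof}
(1) Using a dilation and a chart, any germ of $Z_p$ is isomorphic to the germ of $Z$ at a point close to $p$. That point is conical, and the two tangent cones are isomorphic by (F1).

(2) The potentials in \eqref{eqn:chart} solve $\Delta_\omega\varphi=n$, so they are continuous by (F2). The function $F-\lambda\varphi$ is $\partial\bar\partial$-closed on the regular part of a normal variety. It is therefore locally bounded, by the Grauert-Remmert extension theorem, and so it is continuous. After rescaling, the Einstein constant tends to zero, $F$ tends uniformly to $F(o)$, and the potentials tend uniformly to $R^2$. Weak continuity of the Monge-Amp\`ere operator on the regular part gives $F(o)=0$.

(3) By (2), choose $s$ with $\Phi^s(B_1)\Subset B_1$ and $s^{-2}(\Phi^s)^*\omega_M\in\cS_{M'}(\eps'/2)$. Then take $\eps=s^2\eps'/2$.
\end{proof}

From now on, $M$ is a tangent cone all of whose points are conical. By (1), its own tangent cones have the same property, so we may argue by induction on $m$. The positive constants $K$, $\eps$, $\alpha$, $\kappa$ depend only on $M$ and on the data that are indicated. They may change from line to line. They never depend on the particular metric in $\cS(\eps)$.

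\subsection{The equation on a slice}

Suppose $m>0$. Let $\chi$ be the restriction of $\omega=\ddb\varphi$ to the slices $\{\xi\}\times C$. Let $N$ be the $k\times k$ Schur complement
\begin{equation}\label{eqn:N}
N_{i\bar j}=\varphi_{\xi_i\bar\xi_j}-\langle\bar\partial_x\varphi_{\xi_i},\bar\partial_x\varphi_{\xi_j}\rangle_\chi ,
\end{equation}
with $\det N=1$ if $k=0$. Then \eqref{eqn:MA} becomes
\[
\log(\chi^m/\omega_C^m)=\Psi,\qquad \Psi:=\lambda\varphi+h-\log\det N .
\]
With $T=\omega_C^{-1}\chi-I$, this is
\begin{equation}\tag{$E_0$}
\Delta_C\varphi=m+\Psi-\big(\log\det(I+T)-\tr T\big).
\end{equation}
For a multi-index $a$ in the real coordinates of $\mathbb C^k$, a subscript $a$ denotes $\partial_\xi^a$. Thus $\chi_a$ is the complex Hessian of $\varphi_a$ on the slice. For $a\ne0$, differentiation gives
\begin{equation}\tag{$E_a$}
\Delta_C\varphi_a=\Psi_a+P_a+\tr\big((\omega_C^{-1}-\chi^{-1})\chi_a\big).
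\end{equation}
Here $P_a$ is a linear combination of terms $\tr(\chi^{-1}\chi_{b_1}\cdots\chi^{-1}\chi_{b_j})$ with $0<|b_i|<|a|$.

\section{Estimates up to the singular set}

We prove two theorems in this section. The first bounds the metric by the potential.

\begin{thm}\label{thm:metric}
There are $\eps,\kappa>0$ such that for $\omega,\omega'\in\cS(\eps)$ and all $l\ge0$,
\[
\rho^l|\nabla^l(\omega-\omega')|\le K_l\,d(\omega,\omega')^\kappa\quad\text{on }B_{1/8}^{\reg}.
\]
\end{thm}

Taking $\omega'=\omega_M$ and decreasing $\eps$, we may assume in addition that $\frac12\omega_M\le\omega\le2\omega_M$ on $B_{1/8}^{\reg}$.

For the second theorem, let $\mathcal V$ consist of the real coordinate vector fields of $\mathbb C^k$, together with $R\partial_R$ and $J(R\partial_R)$.

\begin{thm}\label{thm:tangent}
There is $\eps>0$ with the following property. Let $\varphi$ be a bounded potential of $\omega\in\cS(\eps)$, and let $v=V_1\cdots V_j\varphi$ with $j\ge0$ and $V_i\in\mathcal V$. For $U\Subset B_{1/8}$, $l\ge0$ and $\delta>0$,
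\begin{equation}\label{eqn:tangent}
|v|+\rho^l|\nabla^{l+1}v|+\rho^{l+\delta}|\nabla^l\partial\bar\partial v|\le K\quad\text{on }U^{\reg},
\end{equation}
where $K$ depends on $j,l,\delta,U$ and a bound for $|\varphi|$.
\end{thm}

\subsection{Decay at the spine}

Let $G$ be the group of automorphisms of $M$ that commute with dilations and multiply $\omega_M^n$ by a constant. Put $\|g\|=\sup|\log(R\circ g/R)|$. Then $\|g^{-1}\|=\|g\|$ and $\|gg'\|\le\|g\|+\|g'\|$. Comparing volumes of balls shows that the constant above is $e^{O(\|g\|)}$. By Montel's theorem, applied to $g$ and $g^{-1}$, the set $\{\|g\|\le1\}$ is compact.

The next lemma is a uniform version of the decay estimate in \cite[Section 3]{CS}, and we follow the method used there.

\begin{lem}\label{lem:decay}
There are $\alpha,K>0$ such that for small $\eps$ and $\omega\in\cS(\eps)$ there is $g\in G$ with $\|g\|\le K\eps$ and
\[
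(g^*\omega)_{0,t}\in\cS(K\eps t^\alpha),\qquad 0<t\le 1/2 .
\]
\end{lem}

\begin{proof}
Choose $\alpha\le1/2$ so that no homogeneous harmonic function has degree in $(2,2+2\alpha)$.

\emph{Claim.} There is $K_0$ such that for each small $\vartheta$ there is $e_0\in(0,\vartheta)$ with the following property. If $e\le e_0$ and $\omega$ satisfies \eqref{eqn:KE} with
\begin{equation}\label{eqn:step}
d(\omega,\omega_M)<e,\qquad |\lambda|+\sup|F|\le e_0e,
\end{equation}
then $d((g^*\omega)_{0,\vartheta},\omega_M)<\vartheta^\alpha e$ for some volume preserving $g\in G$ with $\|g\|\le K_0e$.

To prove this, take any sequence $\omega_i=\ddb\varphi_i$ with $\varphi_i=R^2+e_iu_i$, $|u_i|\le1$, $e_i\to0$ and $|\lambda_i|+\sup|F_i|=o(e_i)$. It suffices to verify the conclusion along a subsequence. By (F4), we may assume that $u_i$ converges smoothly on compact subsets of $B_1^{\reg}$ to a harmonic function $u$. By \eqref{eqn:harm} and (F3),
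\[
|u-\ell-Q|\le KR^{2+2\alpha},
\]
where $\ell$ is pluriharmonic, $|\ell|\le K$, and $Q$ is as in (F3) with $|Q|\le KR^2$.

Let $g_i$ be the flow of $-\frac14\nabla Q$ for time $e_i$. This field is divergence free and maps $R^2$ to $-Q$. Hence $g_i\in G$ preserves volume and $\|g_i\|\le K_0e_i$. The functions
\[
u_i'(y)=\vartheta^{-2}\big((\varphi_i-e_i\ell)\circ g_i-R^2\big)(\vartheta y)
\]
are bounded by $K\vartheta^{-2}e_i$ on $B_3$. On compact subsets of $B_3^{\reg}$, the quotient $u_i'/e_i$ converges to $\vartheta^{-2}(u-\ell-Q)(\vartheta y)$, which is bounded by $K\vartheta^{2\alpha}$. Apply (F5), then let $i\to\infty$ and $\eta\to0$. We get
\[
\limsup_{i}\ \sup_{B_1}|u_i'|/e_i\le K\vartheta^{2\alpha}.
\]
This is less than $\vartheta^\alpha$ for small $\vartheta$, which proves the claim.

Suppose that \eqref{eqn:step} holds and that $F(o)=0$. Write $F=\lambda\varphi+h$ with $|\varphi-R^2|\le e\le\vartheta$. The gradient estimate for $h$ gives
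\[
\vartheta^2|\lambda|+\sup_{B_{2\vartheta}}|F|\le K\vartheta\,\big(|\lambda|+\sup_{B_1}|F|\big).
\]
Fix $\vartheta$ so that also $K\vartheta\le\vartheta^\alpha$. Then $(g^*\omega)_{0,\vartheta}$ satisfies \eqref{eqn:step} with $\vartheta^\alpha e$ in place of $e$, and its function $F$ still vanishes at $o$. So the claim can be iterated.

Given $\omega\in\cS(\eps)$, choose a dilation $g_0$ with $\|g_0\|\le\eps$ such that $F(o)=0$ for $g_0^*\omega$. Start the iteration at $(g_0^*\omega)_{0,1/2}$ with $e=K\eps$. We obtain $g_j$ with $\|g_j\|\le K\eps\vartheta^{j\alpha}$ and
\[
((g_0\cdots g_j)^*\omega)_{0,\vartheta^j/2}\in\cS(K\eps\vartheta^{j\alpha}).
\]
Let $g$ be a limit point of $g_0\cdots g_j$. Then $\|(g_0\cdots g_j)^{-1}g\|\le K\eps\vartheta^{j\alpha}$. This gives the lemma for $\vartheta^{j+1}/4\le t\le\vartheta^j/4$. For $t\ge1/4$, it follows directly from $\|g\|\le K\eps$.
\end{proof}

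\begin{cor}\label{cor:spine}
Let $\eps$ be small, $\omega\in\cS(\eps)$ and $|\xi|\le1/8$. There is a metric $\omega_{\xi,0}$ such that, for $0<t\le1/4$,
\[
d(\omega_{\xi,t},\omega_{\xi,0})\le K\eps t^\alpha,\qquad \omega_{\xi,t}\in\cS(K\eps).
\]
\end{cor}

\begin{proof}
Apply Lemma \ref{lem:decay} to $\omega_{\xi,1/2}\in\cS(4\eps)$ and put $\omega_{\xi,0}=(g^{-1})^*\omega_M$. Then $d(\omega_{\xi,0},\omega_M)\le K\eps$, and $g^{-1}(B_1)\subset B_2$. Rescaling does not increase $|\lambda|$ or $\sup|F|$. This proves the corollary for $t\le1/8$, and the remaining range is immediate.
\end{proof}

\subsection{The proof of Theorem \ref{thm:metric}}\label{subsec:metric}

If $m=0$, then (F4) bounds all derivatives of $\omega$ and $\omega'$ on $B_{1/2}$. If $\omega-\omega'=\ddb u$ with $|u|\le1$, all derivatives of $u$ are therefore bounded on $B_{1/4}$. Interpolation gives the theorem with $\kappa=1/2$.

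Let $m>0$, and assume the theorem for smaller $m$. Consider the compact set
\[
L=\{(0,x):r(x)=1/2\}.
\]
The tangent cone $M'$ at a point of $L$ has smaller $m$. Let $\eps'$ be its constant in the theorem, and choose $\Phi^s$ by Lemma \ref{lem:charts}(3). Finitely many of the sets $\Phi^s(B_{1/16})$ cover $L$.

Apply the theorem on $M'$ to $s^{-2}(\Phi^s)^*\omega_M$ and $\omega_{M'}$. It shows that $\Phi^s$ changes lengths in $B_{1/8}$ by bounded factors. Since $\Phi^s$ also preserves the singular set, $\rho_M\circ\Phi^s$ is comparable to $\rho_{M'}$ on $B_{1/16}$. It also shows that the difference of the two Levi-Civita connections has $j$-th derivative $O(\rho^{-1-j})$. Hence, for any tensor $T$,
\begin{equation}\label{eqn:equiv}
\textstyle\sum_{j\le l}\rho^j|\nabla^jT|\ \text{ has comparable values in $M$ and in $M'$.}
\end{equation}
Now apply the theorem on each $M'$ to the pullbacks of two metrics. We obtain $\eps_1,\kappa_1>0$ such that
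\begin{equation}\label{eqn:onL}
\rho^l|\nabla^l(\omega-\omega')|\le K_l\,d(\omega,\omega')^{\kappa_1}\quad\text{on }L^{\reg},\qquad \omega,\omega'\in\cS(\eps_1).
\end{equation}

Let $\omega,\omega'\in\cS(\eps)$, where $\eps$ is so small that all the rescalings in Corollary \ref{cor:spine} lie in $\cS(\eps_1)$. Let $d(\omega,\omega')<e<1$ and put $t_0=\frac14e^{1/(2+\alpha)}$. For $t_0\le t\le1/4$ we have $d(\omega_{\xi,t},\omega'_{\xi,t})\le e/t_0^2$. For $t<t_0$, the corollary gives $d(\omega_{\xi,t},\omega_{\xi,t_0})\le Kt_0^\alpha$, and likewise for $\omega'$. So in both cases
\begin{equation}\label{eqn:allscales}
d(\omega_{\xi,t},\omega'_{\xi,t})\le Ke^{\alpha/(2+\alpha)} .
\end{equation}
A point $(\xi,x)\in B_{1/8}^{\reg}$ lies in $A_{\xi,t}(L)$ for $t=2r(x)\le1/4$. The quantity $\rho^l|\nabla^l(\omega-\omega')|$ is invariant under this rescaling. Thus \eqref{eqn:onL} and \eqref{eqn:allscales} prove the theorem with $\kappa=\kappa_1\alpha/(2+\alpha)$. \qed

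\subsection{The linearized equation}

\begin{lem}\label{lem:linear}
There are $\eps,\delta_0>0$ with the following property. Let $\omega\in\cS(\eps)$, let $U'\Subset U\subset B_{1/8}$ be open, and let $v$ be bounded and smooth on $U^{\reg}$. For $l\ge0$ and $0<\delta\le\delta_0$,
\[
\sup_{U'}\big(\rho^l|\nabla^{l+1}v|+\rho^{l+\delta}|\nabla^l\partial\bar\partial v|\big)
\le K\sup_U\Big(|v|+\sum_{j\le l+1}\rho^{j+\delta}|\nabla^j\Delta_\omega v|\Big),
\]
where $K$ depends on $l,\delta,U',U$.
\end{lem}

It matters below that $\eps$ does not depend on $\delta$.

\begin{proof}
For $m=0$ this is the Schauder estimate. Let $m>0$. Cover $L$ by charts as in Section \ref{subsec:metric}, now with $\eps'$ so small that the present lemma also holds on $M'$. By induction and \eqref{eqn:equiv}, there are $\eps_1>0$ and a neighborhood $W\Subset B_1$ of $L$ such that
\begin{equation}\label{eqn:star}
\text{the estimate holds for all $U'\Subset U\subset W$ and $\omega\in\cS(\eps_1)$.}
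\end{equation}
Choose $\eps$ so that the rescalings in Corollary \ref{cor:spine} lie in $\cS(\eps_1)$. Decrease $\delta_0\le1/n$ so that no homogeneous harmonic function on $M$ has degree in $[2-\delta_0,2)$. Normalize the supremum on the right to be one. It suffices to prove the estimate near each point of $U$. At a point outside $S$, it follows from \eqref{eqn:star} after one rescaling.

Consider $(\xi_0,o)\in U$, and let $\xi$ be close to $\xi_0$. Let $g$ be given by Lemma \ref{lem:decay} for $\omega_{\xi,1/2}$, and put $\Theta=A_{\xi,1/2}\circ g$. Since $g^*\omega_M\in\cS(K\eps)$ is homogeneous, Theorem \ref{thm:metric} shows that $\Theta$ is uniformly bi-Lipschitz. In particular, $\rho\circ\Theta$ is comparable to $\rho$. Lemma \ref{lem:decay} and Theorem \ref{thm:metric} also give
\[
|4\Theta^*\omega-\omega_M|\le KR^{\alpha\kappa}
\]
near the vertex. So Lemma \ref{lem:app}, with $s=2-\delta$, applies to $v\circ\Theta$ on a ball whose radius does not depend on $\omega$ or $\xi$. On a ball of uniform radius about $(\xi,o)$, we obtain a pluriharmonic function $H$ with
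\[
|\nabla H|\le K,\qquad |v-H|\le K\operatorname{dist}(\cdot,(\xi,o))^{2-\delta}.
\]

Now let $(\xi,x)$ be a regular point with $t=2r(x)$ small. The functions
\[
v_1=t^{\delta-2}(v-H)\circ A_{\xi,t},\qquad v_2=t^{-1}\big(H-H(\xi,o)\big)\circ A_{\xi,t}
\]
are bounded by $K$ on $B_1$. Their Laplacians with respect to $\omega_{\xi,t}$ are $t^\delta(\Delta_\omega v)\circ A_{\xi,t}$ and $0$, and these have weighted norm at most one. Apply \eqref{eqn:star} to $v_1$ and $v_2$ and scale back. At $(\xi,x)$ we get
\[
\rho^{l+\delta}|\nabla^l\partial\bar\partial v|\le K,\qquad \rho^l|\nabla^{l+1}v|\le K(t^{1-\delta}+1). \qedhere
\]
\end{proof}

\subsection{The proof of Theorem \ref{thm:tangent}}

Each $V\in\mathcal V$ is real holomorphic and multiplies $\omega_M$ by a constant under the Lie derivative. Also, $V$ and $\nabla V$ are bounded on $B_1$, and $\nabla^2V=0$. If $h$ is pluriharmonic, then so is $Vh$, by the gradient estimate. Hence all the functions $V_1\cdots V_jh$ satisfy \eqref{eqn:tangent}, by Lemma \ref{lem:linear}.

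We use induction on $j$. For $j=0$, apply Lemma \ref{lem:linear} to $\Delta_\omega\varphi=n$. For $j\ge1$, the estimate for $V_2\cdots V_j\varphi$ shows that $\rho^l|\nabla^lv|\le K$ for all $l\ge0$. Taking Lie derivatives of the logarithm of \eqref{eqn:MA} gives
\[
\Delta_\omega v=\lambda v+V_1\cdots V_jh+\text{const}+P .
\]
Here $P$ is a sum of contractions of $\omega^{-1}$ with at most $j$ tensors $\partial\bar\partial v'$, where each $v'$ is a derivative of $\varphi$ by fewer than $j$ fields of $\mathcal V$. By Theorem \ref{thm:metric} and the induction hypothesis with $\delta/j$ in place of $\delta$, we have $\rho^{l+\delta}|\nabla^lP|\le K$ on compact subsets of $B_{1/8}$. Lemma \ref{lem:linear} now gives \eqref{eqn:tangent} for $\delta\le\delta_0$, and hence for all $\delta>0$. \qed

\section{Expansion}

We first prove a uniform expansion along one stratum. Theorem \ref{thm:main} and Corollary \ref{cor:main} are deduced from it in the last two subsections. Until then, $m>0$ and $\Gamma=\Gamma(M)$.

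\begin{thm}\label{thm:ray}
There is $\eps>0$ with the following property. Let $\varphi$ be a bounded potential of $\omega\in\cS(\eps)$, and let $q\in\mathbb N$. For $|\xi|<1/20$ and $y\in B_1^{\reg}$ there are numbers $c_{\mu,j}$ with $|c_{\mu,j}|\le K$ and
\[
\Big|\varphi(\xi+ty)-\sum_{\mu\in\Gamma,\ \mu<q}\ \sum_{j\le j_0}c_{\mu,j}\,t^\mu(\log t)^j\Big|\le Kt^{q-1},\qquad 0<t<1/20.
\]
The constants $K$ and $j_0$ depend only on $M$, $q$ and a bound for $|\varphi|$.
\end{thm}

\subsection{Formal discussion of the exponents}

Suppose that the right hand side of $(E_a)$ has exponents in $\Gamma$. Inverting $\Delta_C$ raises them by two and adds harmonic functions. So the nonconstant terms of $\varphi_a$ should have exponents in
\[
\Gamma'=\Sigma\cup(\Gamma+2).
\]
These terms return to the right hand side in three ways: undifferentiated, through a product of two gradients in \eqref{eqn:N}, and through the complex Hessian. The terms of degree less than two are pluriharmonic, so they do not contribute to the Hessian. Conditions (T1)--(T3) give the three corresponding inclusions
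\begin{equation}\label{eqn:closed}
\Gamma'\subset\Gamma,\qquad \Gamma'+\Gamma'-2\subset\Gamma,\qquad (\Gamma'\cap[2,\infty))-2\subset\Gamma .
\end{equation}
By (F2), $\Gamma'\subset(1,\infty)$, and $\Gamma$ is a subset of $[0,\infty)$ with finitely many elements below any bound.

\subsection{Finite expansion}

We consider smooth tensors on $C^{\reg}\cap\{r<r_0\}$, where $r_0\le1/2$ may decrease at each step.

\begin{defn}
A tensor $T$ is in $\tO(q)$ if $|\nabla^lT|\le K_{l,\delta}\,r^q\rho^{-l-\delta}$ for all $l\ge0$ and $\delta>0$. A \emph{monomial} of degree $\mu$ is a tensor $r^\mu(\log r)^jT_0$, where $T_0\in\tO(0)$ is parallel along rays. A tensor has an \emph{expansion of order $q$} if it is a finite sum of monomials of degree less than $q$ and an element of $\tO(q)$. The degrees are required to lie in $\Gamma$, unless another set is named.
\end{defn}

Since $\rho\le r$, a monomial of degree $\mu$ is in $\tO(\mu)$. Also $\tO(q)\cdot\tO(q')\subset\tO(q+q')$.

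\begin{defn}
A function $v$ has a \emph{strong expansion of order $q\ge0$} if
\begin{enumerate}
\item up to an additive constant, $v$ has an expansion of order $q+2$ with degrees in $\Gamma'$, whose coefficients $T_0$ are bounded and whose remainder is bounded by $K_\delta r^{q+2-\delta}$ for all $\delta>0$;
\item $\nabla v$ has an expansion of order $q+1$ with degrees in $\Gamma'-1$;
\item $\partial\bar\partial v$ has an expansion of order $q$.
\end{enumerate}
\end{defn}

All statements about expansions below are uniform, as their proofs show. That is, the radius $r_0$, the bounds on the coefficients and remainders, and the largest power of $\log r$ in the conclusion depend only on $M$ and on the same data in the hypothesis.

\begin{lem}\label{lem:algebra}
(1) If $T_i\in\tO(p_i)$ has an expansion of order $q_i$ for $i=1,2$, then $T_1\otimes T_2$ has an expansion of order $\min(q_1+p_2,q_2+p_1)$. Its degrees are sums of degrees of the factors.

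(2) Let $T\in\tO(\gamma)$, $\gamma>0$, be an endomorphism with $|T|\le1/2$ that has an expansion of order $q$. Then $(I+T)^{-1}-I$ and $\log\det(I+T)$ are in $\tO(\gamma)$ and have expansions of order $q$. Moreover, $\log\det(I+T)-\tr T$ has an expansion of order $q+\gamma$.
\end{lem}

\begin{proof}
(1) Write $T_i=P_i+E_i$ with $E_i\in\tO(q_i)$. Restriction to rays shows that the monomials of $P_i$ of degree less than $p_i$ cancel. So $P_i\in\tO(p_i)$, and we use $T_1T_2=P_1P_2+P_1E_2+E_1T_2$.

(2) Expand in powers of $T$ and use (1). The Taylor remainder of order $j$ is a smooth function of $T$ contracted with $T^{\otimes j}$. It is in $\tO(j\gamma)$, and we take $j$ large.
\end{proof}

\subsection{The proof of Theorem \ref{thm:ray}}

Let $\eps$ be small. We call $\omega$ \emph{normalized} if $\omega_{0,t}\in\cS(\eps t^\alpha)$ for $0<t\le1$. Fix $\gamma>0$ that is at most $\alpha\kappa$ and at most the least positive element of $\Gamma$. In particular $\gamma\le1$. For a normalized metric, Theorem \ref{thm:metric} gives $\rho^l|\nabla^l(\omega-\omega_M)|\le K_lR^\gamma$ near the vertex. Hence, on the slice $\xi=0$,
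\begin{equation}\label{eqn:small}
T,\ N-I\in\tO(\gamma),\qquad |T|+|N-I|\le Kr^\gamma .
\end{equation}
The theorem follows from two lemmas.

\begin{lem}\label{lem:poisson}
If $v$ is bounded and $\Delta_Cv$ has an expansion of order $q\ge0$, then $v$ has a strong expansion of order $q$.
\end{lem}

\begin{lem}\label{lem:boot}
Let $\varphi$ be a bounded potential of a normalized metric. If all the $\varphi_a$ have strong expansions of order $q$ on the slice $\xi=0$, then they all have strong expansions of order $q+\gamma$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:ray}, given the lemmas]
Apply Lemma \ref{lem:decay} to $\omega_{\xi,1/2}$. If $\eps$ is small enough, then
\[
\psi(y)=16\,\varphi\big(\xi+\tfrac14g(y)\big)
\]
is a bounded potential of a normalized metric. By Theorem \ref{thm:tangent}, each $\psi_a$ is bounded, and $\Delta_C\psi_a\in\tO(0)$ on the central slice. Lemma \ref{lem:poisson} gives strong expansions of order $0$ there. Lemma \ref{lem:boot} then gives strong expansions of every order.

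Since $g$ commutes with dilations, $16\varphi(\xi+ty)=\psi(t\zeta,tx)$, where $(\zeta,x)=4g^{-1}(y)\in B_8$. By Theorem \ref{thm:tangent} and Taylor's formula, for small $t$,
\[
\psi(t\zeta,tx)=\sum_{|a|<q}\frac{t^{|a|}\zeta^a}{a!}\,\psi_a(0,tx)+O(t^q).
\]
Insert part (1) of the strong expansions of order $q$. The exponents of $t$ lie in $\Gamma$, because $1\in\Gamma$. The coefficients are bounded, because $r(x)^\mu|\log r(x)|^j$ is bounded for $\mu>0$. The terms with exponent at least $q$ are $O(t^{q-1})$. This proves the estimate for $t$ below a uniform constant. For the remaining $t$ it holds after increasing $K$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:poisson}]
We regard functions on $C$ as functions on $M$ independent of $\xi$. Apply Lemma \ref{lem:linear}, with $\omega=\omega_M$ and a fixed annular region, to the dilates of a function $w$. This shows that for any real $s$,
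\begin{equation}\label{eqn:scaled}
\begin{gathered}
\text{if }\Delta_Cw\in\tO(s)\text{ and }|w|\le K_\delta r^{s+2-\delta}\text{ for all }\delta>0,\text{ then}\\
w\in\tO(s+2),\qquad \nabla w\in\tO(s+1),\qquad \partial\bar\partial w\in\tO(s).
\end{gathered}
\end{equation}
We also note that if $r^\mu\sum_i(\log r)^iT_i\in\tO(\mu)$ and the $T_i$ are parallel along rays, then each $T_i$ is in $\tO(0)$. Indeed, on a fixed annulus the $T_i$ are recovered from finitely many dilates of the sum by Lagrange interpolation.

Consider a monomial $f=r^\mu(\log r)^jf_0$ in the expansion of $\Delta_Cv$. By (F2), $f_0\in L^p(Y)$ for all $p<\infty$. Put $\nu=\mu+2$ and $\Lambda=\nu(\nu+2m-2)$, and let $\mathcal L\ge0$ be the Laplacian of $Y$. For $w=r^\nu b(\log r)$, the equation $\Delta_Cw=f$ reads
\[
(\Lambda-\mathcal L)b(z)+(2\nu+2m-2)b'(z)+b''(z)=4z^jf_0 .
\]
This has a solution that is a polynomial in $z$ of degree at most $j+1$. On the kernel of $\Lambda-\mathcal L$ we use $2\nu+2m-2>0$, and on its orthogonal complement we invert $\Lambda-\mathcal L$. By Moser iteration, starting from the top coefficient, the coefficients of $b$ are bounded. They are smooth on $Y^{\reg}$. By \eqref{eqn:scaled} and the note above, $w$, $\nabla w$ and $\partial\bar\partial w$ are sums of monomials of degrees $\mu+2$, $\mu+1$ and $\mu$.

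Subtracting these solutions, we may assume that $\Delta_Cv\in\tO(q)$. For small $\delta$, no homogeneous harmonic function on $M$ has degree in $[q+2-\delta,q+2)$. Lemma \ref{lem:app} gives $H\in\mathcal H_{q+2}$ with
\[
|v-H|\le K_\delta R^{q+2-\delta}.
\]
A sum of homogeneous functions of degree less than $s$ that is $O(R^s)$ vanishes. So $H$ does not depend on $\delta$, and $H(\xi,x)=H(0,x)$. Thus $H$ is a constant plus homogeneous harmonic functions on $C$, with degrees in $\Sigma$. Apply \eqref{eqn:scaled} to $v-H$ and to each of these functions. Those of degree less than two have zero complex Hessian, by (F3). The Hessians of the others have degrees in $\Gamma$, by \eqref{eqn:closed}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:boot}]
Everything is evaluated at $\xi=0$. We first show that each $\Psi_a$ has an expansion of order $q+\gamma$.

The tensors $\chi_b$ have expansions of order $q$. By \eqref{eqn:small} and Lemma \ref{lem:algebra}, so do all the $(\chi^{-1})_b$. In particular, they are in $\tO(0)$. For $\mu\in\Gamma'$, the number $2\mu-2$ is a positive element of $\Gamma$, so $\mu-1\ge\gamma/2$. Hence $\nabla\varphi_b\in\tO(\gamma/2)$. By \eqref{eqn:closed}, a product $\nabla\varphi_b\otimes\nabla\varphi_{b'}$ is in $\tO(\gamma)$ and has an expansion of order $q+1$. By Lemma \ref{lem:algebra}(1), its contraction with $(\chi^{-1})_{b''}$ has an expansion of order $q+\gamma$.

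It follows from \eqref{eqn:N} that every $N_a$ has an expansion of order $q+\gamma$. By \eqref{eqn:small} and Lemma \ref{lem:algebra}, the same holds for $N^{-1}$, for $\log\det N$, and therefore for every $(\log\det N)_a$. The functions $h_a$ are pluriharmonic, so they have expansions of all orders by Lemma \ref{lem:poisson}. Finally, $\lambda\varphi_a$ has an expansion of order $q+2$. This proves the assertion about $\Psi_a$.

We now use induction on $|a|$. By Lemma \ref{lem:algebra}(2), the right hand side of $(E_0)$ has an expansion of order $q+\gamma$. Lemma \ref{lem:poisson} gives the result for $a=0$. In particular, $\omega_C^{-1}-\chi^{-1}\in\tO(\gamma)$ now has an expansion of order $q+\gamma$.

Let $a\ne0$. In $(E_a)$, the term $P_a$ has an expansion of order $q+\gamma$ by the induction hypothesis. So does the last term, by Lemma \ref{lem:algebra}(1), since $\chi_a\in\tO(0)$ has an expansion of order $q$. Lemma \ref{lem:poisson} completes the induction.
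\end{proof}

\subsection{The proof of Theorem \ref{thm:main}}

For \eqref{eqn:leading}, apply Theorem \ref{thm:metric} to $s^{-2}(\Phi^s)^*\omega$ and $\omega_M$ with $s=16R$, using Lemma \ref{lem:charts}(2) and \eqref{eqn:chart}.

Fix a flag. We choose $\eps_j,s_j\in(0,1)$ in decreasing order of $j$. Each $\eps_j$ is so small that Theorem \ref{thm:tangent} holds on $M_j$, as does Theorem \ref{thm:ray} when $j<d$. Given $\eps_j$ with $j\ge1$, use Corollary \ref{cor:spine} and Lemma \ref{lem:charts}(3) to choose $s_j$ and $\eps_{j-1}$ so that $\Phi_j^{s_j}(B_1)\Subset B_1$ and
\begin{equation}\label{eqn:descend}
\omega'\in\cS_{M_{j-1}}(\eps_{j-1})\ \Longrightarrow\ (s_jt)^{-2}\big(A_{\xi,t,\theta}\circ\Phi_j^{s_j}\big)^*\omega'\in\cS_{M_j}(\eps_j)
\end{equation}
for all $|\xi|,t<1/20$ and all $\theta$. Here we use that the Reeb flow consists of holomorphic isometries fixing $o$. Finally, choose $s_0$ by Lemma \ref{lem:charts}(2). Replacing $\Phi_j$ by $\Phi_j^{s_j}$ only rescales $\xi_j$ and $t_j$. We make this replacement and study $f=\varphi\circ\pi$ on $\mathcal D_{1/20}$.

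Fix $j$, and freeze all variables with index different from $j$. Then
\[
f=\psi(\xi_j+t_je^{i\theta_j}y)\quad (j<d),\qquad f=\psi(\xi_d)\quad (j=d),
\]
where $y\in B_1^{\reg}\subset M_j$ and $\psi$ is the pullback of $\varphi$ to $B_1\subset M_j$. We have $|\psi|\le\sup|\varphi|$. By \eqref{eqn:descend}, $\ddb\psi=b\,\omega'$ with $0<b\le1$ and $\omega'\in\cS_{M_j}(\eps_j)$. Let $\varphi'$ be a potential of $\omega'$ with $|\varphi'|\le2$. Then $\psi+(1-b)\varphi'$ is another uniformly bounded potential of $\omega'$. By linearity, $\psi$ satisfies the conclusions of Theorem \ref{thm:tangent} and, if $j<d$, of Theorem \ref{thm:ray}. The constants do not depend on the frozen variables.

The derivatives of $f$ in $\xi_j$, $\log t_j$ and $\theta_j$ correspond to derivatives of $\psi$ along bounded linear combinations of the fields in $\mathcal V$. So $f$ has bounded pure derivatives of every order in each real coordinate of $(\xi,\log t,\theta)$. Multiplying by a cutoff function on a cube of fixed size and taking the Fourier transform, we see that all mixed derivatives are bounded on $\mathcal D_{1/40}$. Thus $f$ is conormal there.

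Let $j<d$ and $D=t_j\partial_{t_j}$. Given $q$, take $j_0$ from Theorem \ref{thm:ray} for $M_j$, and put
\[
P(z)=\prod_{\mu\in\Gamma(M_j),\ \mu<q}(z-\mu)^{j_0+1}.
\]
For fixed values of all variables but $t_j$, that theorem gives a function $f_q(t_j)$ with $P(D)f_q=0$ and $|f-f_q|\le Kt_j^{q-1}$. All the derivatives $D^l(f-f_q)$ are $O(|\log t_j|^{j_0})$. We use the interpolation inequality
\[
\|u\|_{C^l}\le K\|u\|_{C^0}^{1-l/l'}\|u\|_{C^{l'}}^{l/l'}
\]
with $l'$ large, on intervals of unit length in $\log t_j$. It gives $|P(D)f|\le Kt_j^{q-2}$ on $\mathcal D_{1/40}$. Since $P(D)f$ is conormal, a second interpolation, now in all variables, shows that each derivative of $P(D)f$ is $O(t_j^{q-3})$. As $q$ is arbitrary, $f$ is polyhomogeneous.

It remains to prove the covering statement. Consider an initial part $\Phi_0,\dots,\Phi_j$ of a flag. We claim that there are finitely many flags extending it such that the maps $A_{\xi_j,t_j,\theta_j}\circ\Phi_{j+1}\circ\cdots\circ\Phi_d$, on the domains just found, cover the regular part of a neighborhood of the vertex of $M_j$. We argue by induction on $n-k_j$. The claim is trivial if $M_j$ is flat. Otherwise, apply the induction hypothesis to a chart at each point of the compact set $L\subset M_j$, and keep finitely many of the resulting neighborhoods that cover $L$. Let $c$ be the least of the constants of the flags so obtained. Every regular point near the vertex is $A_{\xi,t}(y)$ with $y\in L^{\reg}$ and $|\xi|,t<c$. This proves the claim, and the case $j=0$ is the covering statement. \qed

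\subsection{The proof of Corollary \ref{cor:main}}

In case (1), the two conditions are equivalent by \cite[Theorem 1.1]{NO}. So in both cases $X$ has a polarized smoothing, and $X$ with its singular Ricci-flat metric is a limit space \cite{RZ,DS1}. We must check (S).

In case (1), \cite[Theorem 1.1]{NO} shows that each analytic germ of $X$ is isomorphic to the germ of its metric tangent cone at the vertex. In case (2), a Ricci-flat K\"ahler cone is K-polystable, so the two-step degeneration of its vertex is the cone itself. This degeneration computes the metric tangent cone \cite{LWX}. In both cases every point of $X$ is conical, and Theorem \ref{thm:main} applies. \qed

\appendix

\section{A decay estimate for the linear equation}

We prove the lemma used in the proofs of Lemmas \ref{lem:linear} and \ref{lem:poisson}. It uses only (F2) and (F3). The method is the approximation and iteration argument of Caffarelli \cite{Caf}. We assume $m>0$.

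\begin{lem}\label{lem:app}
Let $0<\delta\le1/n$, and let $s\ge2-\delta$ not be the degree of a homogeneous harmonic function on $M$. There are $\eta,K>0$ with the following property. Let $\omega$ be a K\"ahler metric on $B_1^{\reg}$ with $|\omega-\omega_M|\le\eta$, and assume that $s<2$ or $\omega=\omega_M$. If $v$ is smooth on $B_1^{\reg}$ and
\[
|v|\le1,\qquad |\Delta_\omega v|\le R^{s-2+\delta}\rho^{-\delta},
\]
then there is $H\in\mathcal H_s$ with $|H|+|\nabla H|\le K$ and $|v-H|\le KR^s$ on $B_1$.
\end{lem}

\begin{proof}
Choose $s'>s$ with $\mathcal H_{s'}=\mathcal H_s$. Let $K_{s'}$ be as in \eqref{eqn:harm}, and fix $\vartheta<1/2$ with $K_{s'}\vartheta^{s'}\le\vartheta^s/2$. We claim that for small $\eta$, the conditions $|v|\le1$ and $|\Delta_\omega v|\le\eta\rho^{-\delta}$ imply
\[
|v-H_0|\le\vartheta^s\ \text{ on }B_\vartheta\qquad\text{for some }H_0\in\mathcal H_s\text{ with }\sup_{B_1}|H_0|\le K_{s'} .
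\]
Otherwise take counterexamples $v_i$ with $\eta_i\to0$. We have $\rho^{-\delta}\in L^{2n}(B_1)$. By (F2), a subsequence converges locally uniformly, and weakly in $W^{1,2}_{loc}$, to a harmonic function. This contradicts \eqref{eqn:harm}.

Replace $v$ by $\eta v$. In both cases of the lemma $\Delta_\omega H_0=0$; for $s<2$ this is because of (F3). Therefore the function $\vartheta^{-s}(v-H_0)(\vartheta y)$ is bounded by one on $B_1$, and its Laplacian with respect to $\omega_{0,\vartheta}$ is again bounded by $\eta R^{s-2+\delta}\rho^{-\delta}$. Iterating the claim, we obtain a bounded sequence $H_j\in\mathcal H_s$ with
\[
\Big|v(y)-\sum_{j<i}\vartheta^{js}H_j(\vartheta^{-j}y)\Big|\le\vartheta^{is}\quad\text{on }B_{\vartheta^i}.
\]
The component of degree $\sigma<s$ of the $j$-th term has norm $O(\vartheta^{j(s-\sigma)})$. So the series converges in $\mathcal H_s$, and its tail from $j=i$ on is $O(\vartheta^{is})$ on $B_{\vartheta^i}$. Its sum is the required $H$.
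\end{proof}

\end{document}
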